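\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Uthick}{\mathcal U_{\rm thick}}
\newcommand{\Uthin}{\mathcal U_{\rm thin}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Unavoidable Fattening in Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in $\RR^8$, fattening cannot be removed from one-parameter
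families of mean curvature flows by perturbation. Every isotopy class of
compact, connected, smoothly embedded hypersurfaces, including the class of
the round sphere, contains a connected open set that is cut in two by a wall
of hypersurfaces that fatten at their first singular time. The flow jumps
across the wall. No symmetry is assumed. The singularity is modeled on the
minimal cone over $S^1\times S^5$, which is stable but does not minimize area.
\end{abstract}

\keywords{Mean curvature flow, fattening, level set flow, minimal cones}
\maketitle
\tableofcontents

\section{Introduction}

Evans and Spruck~\cite{ES} conjectured that the level set flow of a compact,
smoothly embedded hypersurface never fattens, that is, never develops an
interior. Ilmanen and White~\cite{IW} showed that this already fails for
surfaces:

\begin{theorem*}
In every large genus, some compact, smoothly embedded surface in $\RR^3$
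fattens at its first singular time.
\end{theorem*}

A hypersurface that fattens has more than one evolution. If only one
hypersurface is to be flowed, the difficulty is easily evaded, because at most
countably many leaves of a foliation can fatten. But in order to use the flow
to study \emph{spaces} of hypersurfaces, one has to flow whole families. It is
therefore important to know how large the set of fattening hypersurfaces is.
Is it so small that a generic path misses it, or can it form walls? The known
constructions do not answer this question. They produce special examples, in
which the unstable modes of a shrinker are controlled by symmetry or by tuning
one parameter for each mode.

In this paper, we show that walls exist. Let $\Hh$ be the space of compact,
connected, smoothly embedded hypersurfaces in $\RR^8$, with the smooth
topology. For $M\in\Hh$, let $F_t(M)$ be the level set flow of $M$ at time $t$.
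Its complement consists of an inside and an outside (see~\S\ref{background}).
Let
\[
 \CC=\{(x,y)\in\RR^2\times\RR^6:\ |y|^2=5|x|^2\}.
\]
We prove:

\begin{theorem}\label{main}
Every connected component of $\Hh$ contains a connected open set $\Uu$ that is
the union of three disjoint, nonempty sets $\Uthick$, $\Uthin$, and $\Ww$, the
first two of them open, such that the following hold for a certain closed ball
$B_0\subset\RR^8$.
\begin{enumerate}[\upshape(i)]
\item If $M\in\Ww$, then the first singular time $T$ of the flow is at most
$1/2$. There is exactly one singular point at that time, and every tangent flow
there is a static, multiplicity one cone congruent to $\CC$.
\item If $M\in\Ww$, then $F_t(M)$ has nonempty interior for every $t\in(T,1]$,
and $F_1(M)$ contains $B_0$.
\item If $M\in\Uthick$, then the flow is smooth for $0\le t\le1$, and $B_0$ lies
inside $F_1(M)$. If $M\in\Uthin$, then $B_0$ lies outside $F_1(M)$.
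\end{enumerate}
\end{theorem}

A path in $\Uu$ from $\Uthick$ to $\Uthin$ has to meet $\Ww$. Thus:

\begin{corollary}
In every isotopy class of compact, connected hypersurfaces in $\RR^8$, there is
a nonempty open set of one-parameter families, each of which has a member that
fattens.
\end{corollary}

By the remark about foliations, the set of fattening hypersurfaces has no
interior. So it cannot be larger than in Theorem~\ref{main}: fattening occurs in
codimension one.

Assertion~(i) is proved in \S\ref{leaves}--\S\ref{existence}. Apart from
Theorem~\ref{mazet}, those sections use only ODEs and standard facts about
minimal hypersurfaces and smooth mean curvature flow. The main step is an
estimate (Theorem~\ref{estimate}) for flows that are close, at all scales, to
$\CC$ or to one of its minimal smoothings. It is uniform as the smoothing
degenerates to the cone. Assertions~(ii) and~(iii) are proved
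in~\S\ref{fattening}.

The theorem is specific to $\RR^8$. We do not know whether walls exist in lower
dimensions. In $\RR^3$ there are none in the class of spheres, which never
fatten by the work of Bamler and Kleiner~\cite{BK}. Chu and Sun~\cite{CS} showed
that singularities of genus one cannot be removed from certain one-parameter
families of surfaces, but those singularities are not known to cause fattening.

Further fattening examples in $\RR^3$ come from Ketover's shrinkers~\cite{K}.
Lee and Zhao~\cite{LZ} gave examples in $\RR^4,\dots,\RR^7$, using shrinkers of
Angenent, Ilmanen, and Vel\'azquez and the criterion of Chodosh,
Daniels-Holgate, and Schulze~\cite{CDS}. Hoffman, Mart\'in, and
White~\cite{HMW} and Chen~\cite{Ch} showed that one singularity can have
continuations of arbitrarily large genus. In all of these works, the
singularity is modeled on a smooth shrinker.

Flows whose singularities are modeled on stable quadratic cones were first
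constructed, with rotational symmetry, by Vel\'azquez~\cite{V}; see
also~\cite{St,ADS}. The flows on our wall should be thought of as nonsymmetric
versions of the first of his solutions, although we do not use them. Simoes~\cite{Sim}
discovered that $\CC$ does not minimize area, and Lin~\cite{Lin} showed that it
does minimize on one side. That a nonminimizing cone has a nonstatic evolution
is known from~\cite{I,D}. Our approach to the main estimate is in the spirit of
Simon's proof of the Schauder estimates~\cite{Si} and of the work of Edelen and
Spolaor~\cite{EdS} on minimal hypersurfaces near quadratic cones. From~\cite{IW}
we take the idea of locating a critical flow between thick and thin ones, and
the ``popping'' argument for fattening, which goes back to~\cite{W2}.

\section{Overview}\label{overview}

Here we introduce the main objects and explain why Theorem~\ref{main} is true.
The proofs begin in~\S\ref{leaves}.

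We write $p=(x,y)\in\RR^2\times\RR^6$ and $r=|p|$, and we let
\[
 G=O(2)\times O(6),\qquad W=\{|y|^2\le5|x|^2\}.
\]
The interior of $W$ is foliated, in the manner of Hardt and Simon~\cite{HS}, by
the dilates $S_\lambda=\lambda S$ of a smooth, $G$-invariant minimal
hypersurface $S\cong S^1\times\RR^6$ (Lemma~\ref{profiles}). We call the
$S_\lambda$ \textbf{leaves}. The points of $S_\lambda$ nearest the origin form a
circle of radius $\lambda$. We let $S_0=\CC$.

The unit normal $\nu$ to $\CC$ points into $W$, and the unit normal to a leaf
points away from the side that contains the origin. Compact hypersurfaces are
oriented by the outward normal. We let $A$ be the second fundamental form and
$V=\vec H\cdot\nu$ be the normal velocity under the flow. The letters $C$ and $c$
denote positive constants, and $\asymp$ means comparability up to such
constants.

\begin{definition}\label{modeled}
A hypersurface $M\in\Hh$ is \textbf{$\delta$-modeled}, with \textbf{center} $z$
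and \textbf{waist} $\lambda\in(0,1]$, provided
\begin{enumerate}
\item $M$ is disjoint from $B(z,\lambda/2)$.
\item For each $R\in[\lambda,1/\delta]$, there is a $Q\in O(8)$ such that the
part of $R^{-1}(M-z)$ in the shell $\{1/2<r<4\}$ is a nonempty normal graph, with
matching orientation, over a region of $QS_{\lambda/R}$, of a function with
$C^5$ norm less than $\delta$.
\item $|A|<3\delta$ outside $B(z,1/\delta)$.
\end{enumerate}
A smooth flow $M(t)$, $t\in[0,1]$, is $\delta$-modeled if each $M(t)$ is.
\end{definition}

Note that there is no lower bound on the waist.

\begin{example}
Cut off the side of $S_{\lambda_0}$ that contains the origin by a very large
ball, and round the edge. The result is bounded by a sphere shaped like a red
blood cell, with a thin spot at the center. In~\S\ref{admissible}, we perturb
this sphere so that its initial velocity near the center is approximately
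$a(1-r^{-2})$, where $a>0$ is small. The result is called $M_{a,\lambda_0}$. A
hypersurface is \textbf{admissible} if it is very close to one of the
$M_{a,\lambda_0}$ with $a^{2/5}\le\lambda_0\le1/10$. The admissible
hypersurfaces form an open subset of $\Hh$.
\end{example}

We will fix a small $\delta$ and then a much smaller $a$.

\begin{definition}
An admissible hypersurface is \textbf{thick} if its flow is smooth for
$0\le t\le1$ and is $\delta$-modeled. It is \textbf{critical} if it is a limit of
thick hypersurfaces but is not thick. Otherwise it is \textbf{thin}.
\end{definition}

\begin{theorem}\label{open}
The set of thick hypersurfaces is open. It contains every admissible
hypersurface with $\lambda_0=1/10$, and it contains none with
$\lambda_0=a^{2/5}$.
\end{theorem}

It follows that the critical hypersurfaces separate the thick ones from the
thin ones. They form the wall.

The intuition is as follows. On the cone, the linearized flow with initial
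velocity $a(1-r^{-2})$ has velocity $ar^{-2}(r^2+6t-1)$. The leaf $S_\lambda$
differs from the cone by a multiple of $\lambda^3r^{-2}$. Thus we expect that
\[
 \lambda(t)^3\approx\lambda_0^3+ca(3t^2-t):
\]
the waist first shrinks and then grows. The flow remains modeled as long as the
waist moves slowly at its own scale, that is, as long as
$|\lambda\lambda'|$ is small. Now a \emph{positive} function with bounded second
derivative satisfies $|h'|\le C\sqrt h$ (Glaeser's inequality). For
$h=\lambda^3$, this gives $|\lambda\lambda'|\le C\sqrt\lambda$. So, paradoxically,
the smaller the waist, the better the flow is modeled. The only way to leave
the set of thick hypersurfaces is for the minimum of the waist to reach zero.
Theorems~\ref{estimate} and~\ref{slow} make this rigorous without any symmetry.

For a critical hypersurface, the waist closes at some instant. One continuation
is the limit of the thick flows, which stays close to the cone. But the cone
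does not minimize area on the other side, so there is a second continuation, in
which a hole is punched through the thin spot and expands at the rate $\sqrt t$.
The region between the two is the fat set.

\section{Level Set Flow and Mazet's Theorem}\label{background}

For $M\in\Hh$, let $u(p,t)$ be the solution of the level set equation whose
initial value is the signed distance to $M$, negative inside and truncated at
$\pm1$. Then $F_t(M)=\{u(\cdot,t)=0\}$. The \textbf{inside} and \textbf{outside}
of $F_t(M)$ are the sets where $u(\cdot,t)<0$ and $u(\cdot,t)>0$. We use the
following standard facts \cite{ES,CGG,W1}.
\begin{enumerate}[(L1)]
\item The function $u$ is continuous, and it depends continuously on $M$ in the
supremum norm. As long as the classical flow $M(t)$ is smooth, $F_t(M)=M(t)$,
and the inside is the open region that $M(t)$ bounds.
\item If $M$ lies strictly inside $\tilde M$, then $u>0$ wherever $\tilde u\ge0$.
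\item For $k>0$, the sets $\{u(\cdot,t)\le-k\}$ remain disjoint from any smooth
flow of compact hypersurfaces with boundary, provided they are disjoint from it
initially and are always disjoint from its boundary.
\end{enumerate}

We also use the case of $\CC$ in the following classification.

\begin{theorem}[Mazet \cite{M}]\label{mazet}
Let $\Sigma$ be a smooth, properly embedded minimal hypersurface in Euclidean
space whose tangent cone at infinity is the minimal cone over a product
$S^j\times S^k$, with multiplicity one. Then $\Sigma$ is similar to one of the
two smooth, $O(j+1)\times O(k+1)$-invariant minimal hypersurfaces asymptotic to
that cone. They are diffeomorphic to $S^j\times\RR^{k+1}$ and
$\RR^{j+1}\times S^k$.
\end{theorem}

\section{Leaves}\label{leaves}

Let $S$ be the smooth, $G$-invariant minimal hypersurface through the unit circle
in $\RR^2\times\{0\}$, and let $S'$ be the one through the unit sphere in
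$\{0\}\times\RR^6$. The following facts are essentially those of Lin and Simoes.
We include a short proof.

\begin{lemma}\label{profiles}
The dilates of $S$ foliate the interior of $W$. On $S$, we have $p\cdot\nu>0$,
$|A|\asymp1/r$, and
\begin{equation}\label{decay}
 p\cdot\nu=\kappa r^{-2}(1+O(1/r))
\end{equation}
for some $\kappa>0$, with the corresponding estimates for derivatives. The
hypersurface $S'$ crosses $\CC$ transversely.
\end{lemma}

\begin{proof}
Write the profile curve as $(|x|,|y|)=(r\cos\theta,r\sin\theta)$. It is a
geodesic for the length element $r^6\cos\theta\sin^5\theta\,ds$. Thus the angle
$\alpha$ from the radial direction to its tangent satisfies
\[
 r\frac{d\alpha}{ds}=g\cos\alpha-7\sin\alpha,
 \qquad g=5\cot\theta-\tan\theta.
\]
The cone is given by the zero $\theta_*$ of $g$. The profiles of $S$ and $S'$
leave the axes $\theta=0$ and $\theta=\pi/2$ perpendicularly. Until they meet the
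cone, $|\alpha|$ stays in $(0,\pi/2)$, so $r$ increases and $\theta$ moves
monotonically toward $\theta_*$. Using primes for derivatives in $\log r$, we have
\[
 \theta''=(1+\theta'^2)(g-7\theta').
\]
Since $dg/d\theta=-12$ at $\theta_*$, the equilibrium is a node with exponents
$-3$ and $-4$. Let $n=g/\theta'$ and $\xi=5\cot^2\theta$. A profile that never
meets the cone converges to the node, and then $n\to4$ or $n\to3$ according to
whether the exponent is $-3$ or $-4$. The equation becomes
\[
 2\xi(1-\xi)(5+\xi)\frac{dn}{d\xi}=P(\xi,n),
\]
where
\[
 P(\xi,n)=(7-n)\bigl(5(1-\xi)^2+\xi n^2\bigr)-n(1+\xi)(5+\xi).
\]

On $S$, $\xi$ decreases from $\infty$, and $n$ starts at $35/6$. Since
$P(\xi,\frac72)=\frac72\xi(4\xi-\frac{15}4)>0$ for $\xi>1$, we have $n>7/2$
throughout. Thus $0<\theta'<2g/7$, so $S$ never meets the cone, and the exponent
is $-3$. This gives the foliation, and it gives~\eqref{decay} because
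$p\cdot\nu=r\sin\alpha$. Two of the principal curvatures are, up to sign,
$|\nu_x|/|x|$ and $|\nu_y|/|y|$. Hence $|A|>0$. Also $r|A|\to\sqrt6$ at infinity.

On $S'$, $\xi$ increases from $0$, and $n=\frac72-\frac{21}{32}\xi+O(\xi^2)$.
For $N(\xi)=\frac72-\frac35\xi$ and $0<\xi\le1$,
\[
 P(\xi,N)-2\xi(1-\xi)(5+\xi)\frac{dN}{d\xi}
 =\xi\Bigl(-\frac98-\frac{11}{20}\xi+\frac{57}{50}\xi^2
   +\frac{27}{125}\xi^3\Bigr)<0.
\]
(The cubic is convex on $[0,1]$ and negative at both ends.) Thus $n<N$ for as
long as $0<\xi<1$. Since $N(1)<3$, the profile has to meet the cone. It does so
transversely by uniqueness for ODEs.
\end{proof}

\begin{lemma}\label{rigidity}
The following holds if $\delta$ is small. Let $\lambda\ge0$, and let $\Sigma$ be
a minimal hypersurface, properly embedded in $\RR^8\setminus\{0\}$, that
satisfies conditions (1) and (2) of Definition~\ref{modeled} with $z=0$, for all
$R>\lambda$. If $\lambda=0$, then $\Sigma$ is a rotation of $\CC$. If
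$\lambda>0$, then $\Sigma$ is congruent to a leaf.
\end{lemma}

\begin{proof}
The link of $\CC$ is $S^1(\sqrt{1/6})\times S^5(\sqrt{5/6})$. The eigenvalues of
its Laplacian are $6j^2+\frac65k(k+4)$, and its Jacobi operator is $\Delta+12$.
So the kernel is given by $j=k=1$ and consists of infinitesimal rotations. By
the implicit function theorem, every nearby minimal hypersurface of $S^7$ is a
rotation of the link.

By (2), $\Sigma$ has bounded area ratios. Its tangent cones at infinity, and at
the origin if $\lambda=0$, have multiplicity one and have links that are
$C\delta$-close to that of a rotation of $\CC$. Hence they are rotations of
$\CC$. If $\lambda=0$, the densities at $0$ and at $\infty$ agree, so $\Sigma$ is
a cone by monotonicity. If $\lambda>0$, then $\Sigma$ is diffeomorphic to
$S^1\times\RR^6$ by (2), and we apply Theorem~\ref{mazet}.
\end{proof}

\begin{lemma}\label{expander}
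There is a compact, smooth hypersurface with boundary
$E\subset\RR^8\setminus\{0\}$ such that $t\mapsto\sqrt t\,E$ moves by mean
curvature, $\partial E$ lies in the interior of $W$, and the cone over $E$
contains a conical neighborhood of the closure of $\RR^8\setminus W$.
\end{lemma}

\begin{proof}
Consider the $G$-invariant solution of $\vec H=\eps p^\perp/2$ through the unit
sphere in $\{0\}\times\RR^6$. As $\eps\to0$, it converges to $S'$ on compact
pieces of the profile. So for small $\eps>0$, its profile runs from
$\theta=\pi/2$ to a point with $\theta<\theta_*$. Cut it off there, and dilate by
$\sqrt\eps$.
\end{proof}

\section{Jacobi Fields}\label{jacobi}

On the leaf $S_\lambda$, let
\[
 \psi=\frac{p\cdot\nu}{\kappa\lambda^3}=\lambda^{-2}\Psi(r/\lambda).
\]
On the cone, let $\psi=r^{-2}$. Then $\psi\asymp r^{-2}$, and $\psi$ depends
continuously on $\lambda\ge0$ away from the origin. It is annihilated by
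$L=\Delta+|A|^2$. A leaf whose parameter changes at the rate $\lambda'$ has
normal velocity
\begin{equation}\label{dilation}
 \kappa\lambda^2\lambda'\,\psi.
\end{equation}
The function $v\psi$ solves the linearized flow equation $\partial_t=L$ if and
only if
\begin{equation}\label{heat}
 \partial_tv=\Ll v,\qquad \Ll v:=\psi^{-2}\operatorname{div}(\psi^2\nabla v).
\end{equation}
On the cone, $\Ll v=v_{rr}+2r^{-1}v_r+r^{-2}\Delta_{\rm link}v$.

On $S$, let $\omega$ be a smooth $G$-invariant solution of $\Ll\omega=1$. In terms
of arc length $s$ along the profile,
$d\omega/ds=J^{-1}\int_0^sJ$, where $J=\psi^2|x||y|^5$. By~\eqref{decay},
$\omega=r^2/6+O(r)$ and $|\nabla\omega|^2/\omega\to2/3$ at infinity. Adding a
constant, we arrange that
\[
 \omega\asymp r^2,\qquad |\nabla\omega|^2\le\tfrac34\omega.
\]
We define $\omega$ on $S_\lambda$ by scaling, so that still $\Ll\omega=1$. On the
cone, we let $\omega=r^2/6$. In all cases,
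\begin{equation}\label{barriers}
 L(\psi\omega)=\psi,\qquad
 \Ll\,\omega^{-1/6}\le-\tfrac1{48}\,\omega^{-7/6},\qquad
 \Ll(1+\omega)^2\le4(1+\omega)^2.
\end{equation}

\begin{theorem}\label{liouville}
Let $v$ solve~\eqref{heat} on $\Sigma\times I$, where $\Sigma$ is a leaf or is
$\CC\setminus\{0\}$.
\begin{enumerate}[\upshape(1)]
\item If $I=[0,T]$, if $v(\cdot,0)=0$, and if $|v|\le C(r^{-1/4}+r^2)$, then
$v=0$.
\item If $I$ is unbounded below and
$|v|\le C(1+r^{-1/4})(1+r+|t|^{1/2})^{7/4}$, then $v$ is constant.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), compare $\pm v$ with $\eps(\omega^{-1/6}+e^{4t}(1+\omega)^2)$, which
dominates both at the vertex and at infinity, and let $\eps\to0$.

For (2), we first show that $v$ is independent of time. Fix $h>0$ and $t_0\in I$,
and let $d(\cdot,t)=v(\cdot,t)-v(\cdot,t-h)$. Consider the region
$\{\omega\le R^2\}\times[t_1,t_0]$, where $t_1=t_0-R^{2.1}$ and $R$ is large. On
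the lateral boundary, interior estimates give
$|d|\le CR^{-2}(R^{1.05})^{7/4}\le CR^{-0.1}$. At time $t_1$, we have
$|d|\le CR^3\omega^{-1/6}$. By~\eqref{barriers} and the maximum principle,
\[
 |d|\le CR^{-0.1}+CR^3\exp\Bigl(-\frac{t-t_1}{48R^2}\Bigr)\omega^{-1/6}.
\]
(On the cone, $d=o(\omega^{-1/6})$ at the vertex.) Letting $R\to\infty$ gives
$d(\cdot,t_0)=0$.

Thus $\Ll v=0$. Let $\bar v$ be the average of $v$ over $G$. Then
$J\,d\bar v/ds$ is constant. The constant is $0$, by smoothness on a leaf and by
the bound at the vertex on the cone. So $\bar v$ is constant.

Let $m^2$ be the average of $(v-\bar v)^2$ over $G$. The first nonzero eigenvalue
of the orbit through $(x,y)$ is $q=\min\{|x|^{-2},5|y|^{-2}\}$, so
$\Ll m\ge qm$ where $m>0$. At infinity, $r^2q\to6$, whereas
$\Ll r^\beta=(\beta(\beta+1)+o(1))r^{\beta-2}$. Hence $r^{15/8}$ is a
supersolution for $\Ll-q$ on a region $\{r\ge r_0\}$. Comparing $m$ with
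$m(r_0)+\eps r^{15/8}$ gives $m\le m(r_0)$ there. On the cone, comparing with
$m(r_0)+\eps\omega^{-1/6}$ gives the same bound for $r\le r_0$. So in both cases
$m$ attains its maximum. Since $q>0$, the maximum is $0$.
\end{proof}

\section{Admissible Hypersurfaces}\label{admissible}

Fix a compact region $K_*$ that coincides in $B(0,3)$ with the closure of
$\RR^8\setminus W$, and whose boundary is connected and is smooth away from the
origin. Constants may depend on $K_*$. Fix a cutoff function $\chi\ge0$ equal to
$1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

For small $a>0$ and $\lambda_0\in[a^{2/5},1/10]$, we define $M_{a,\lambda_0}$ in two
steps. Far from the origin, $S_{\lambda_0}$ is a normal graph over $\CC$. First we
multiply the graph function by $\chi(ar)$, and we continue the resulting
hypersurface by $a^{-1}\partial K_*$ in $\{r\ge2/a\}$. Then we replace the part in
$\{r\le2a^{-1/10}\}$ by the normal graph over $S_{\lambda_0}$ of
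\begin{equation}\label{bump}
 a\,\chi(a^{1/10}r)\Bigl(\frac{r^2}{20}-\psi\omega\Bigr).
\end{equation}

If $K_*$ is obtained by rounding the edge of $B(0,4)\setminus W$ in a
$G$-invariant way, then $M_{a,\lambda_0}$ is isotopic to a round sphere. Taking a
boundary connected sum away from $B(0,3)$, we can put $M_{a,\lambda_0}$ in any
prescribed component of $\Hh$.

\begin{definition}
A hypersurface is \textbf{admissible}, with parameter $\lambda_0$, if it is the
normal graph over $M_{a,\lambda_0}$ of a smooth function with $C^{12}$ norm less
than $a^{20}$.
\end{definition}

The function~\eqref{bump} is $O(a(1+r^2))$, and $a/\lambda_0\le a^{3/5}$. Hence an
admissible hypersurface satisfies
\begin{equation}\label{initial-bounds}
 |\nabla^kA|\le Cr^{-1-k},\qquad |\nabla^kV|\le Ca(1+r^{-2-k})
 \qquad(k\le10).
\end{equation}
Linearizing the mean curvature and using~\eqref{barriers}, we find that
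\begin{equation}\label{initial-speed}
 V=a(\ell-\psi)+O\bigl(a^{3/2}(1+r^{-2})\bigr)
 \qquad\text{for } r\le\tfrac12a^{-1/10}.
\end{equation}
Here $\ell=L(r^2)/20=(14+r^2|A|^2)/20$ and $\psi$ are evaluated at the
corresponding point of $S_{\lambda_0}$. The function $\ell$ is bounded
independently of $\lambda_0$, and it equals $1$ on the cone.

\begin{lemma}\label{nested}
If $a$ is small, the region bounded by $M_{a,\lambda_0}$ is a nondecreasing
function of $\lambda_0$.
\end{lemma}

\begin{proof}
Outside the support of~\eqref{bump}, this holds because the leaves form a
foliation. Inside, as $\lambda_0$ increases, the leaf moves outward with speed
$\asymp\lambda_0^2r^{-2}$. Now $\psi\omega=1/6+O(\lambda_0/r)$, with the
corresponding derivative estimates. So along the normal trajectories of the
leaves, the function~\eqref{bump} changes at the rate $O(a/r)$. This is
negligible, because $ar\le2a^{9/10}$ and $\lambda_0^2\ge a^{4/5}$. The turning of
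the normal is also negligible, because the function~\eqref{bump} is $o(r)$ as
$a\to0$.
\end{proof}

\section{Modeled Flows}\label{flows}

In this section and the next, $M(t)$, $t\in[0,1]$, is a $\delta$-modeled flow
whose initial hypersurface is admissible, and $\delta$ and $a$ are small. For
each $t$, choose a center $z(t)$ and a waist $\lambda(t)$. They need not be
continuous. At a spacetime point $X=(p,t)$ of the flow, let
\[
 \rho=|p-z(t)|,\qquad
 \psi=\lambda(t)^{-2}\Psi(\rho/\lambda(t)),\qquad
 f=\frac V\psi.
\]
(We extend $\Psi$ to $[0,1]$ as a constant.) Thus $\psi\asymp\rho^{-2}$. Recall
that
\begin{equation}\label{V-equation}
 \partial_tV=\Delta V+|A|^2V
\end{equation}
along the normal trajectories of the flow.

By Definition~\ref{modeled}, where $\rho\le1/\delta$ we have
\begin{equation}\label{basic}
 |A|\asymp1/\rho,\qquad \rho^{k+1}|\nabla^kV|\le C\delta\quad(k\le3),
\end{equation}
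and the area of $\{\rho\le R\}$ is at most $CR^7$. The time derivative of $A$ is
linear in $V$ and $\nabla^2V$. So along normal trajectories in this region,
\begin{equation}\label{drift}
 \bigl|\partial_t|A|^{-2}\bigr|\le C\bigl(\rho^3|\nabla^2V|+\rho|V|\bigr)
 \le C\delta.
\end{equation}
Hence the curvature bound persists on parabolic neighborhoods of size comparable
to $\rho$. The interior estimates of~\cite{EH}, together
with~\eqref{initial-bounds} near time $0$, give
\begin{equation}\label{derivatives}
 |\nabla^kA|\le C\min\{\rho,1\}^{-1-k}\qquad(k\le8).
\end{equation}
Smooth convergence will mean convergence in $C^8$, up to and including the
initial time.

\begin{lemma}\label{limits}
Let $M_j(\cdot)$ be $\delta_j$-modeled flows as above, let $t_j\in[0,1]$, and let
$\lambda_j(t_j)/2\le r_j\le1$. Suppose that either
\begin{enumerate}[\upshape(a)]
\item $\delta_j\to0$, or
\item $r_j\to0$, and $\rho|V|\le C\rho^{1/10}$ wherever $\rho\le c$, with $C$ and
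$c$ independent of $j$.
\end{enumerate}
Then a subsequence of the flows
\[
 t\mapsto r_j^{-1}\bigl(M_j(t_j+r_j^2t)-z_j(t_j)\bigr)
\]
converges to the static flow of a hypersurface $\Sigma$ congruent to some
$S_\mu$. If $\lambda_j(t_j)/r_j\to0$, then $\Sigma$ is a rotation of $\CC$, the
convergence is smooth away from the origin, and the rescaled centers and waists
tend to $0$ locally uniformly in time. Otherwise $\mu>0$, and the convergence is
smooth. In case {\upshape(a)}, $\Sigma$ is a rotation of $S_\mu$, and the rescaled
functions $\rho$ and $\psi$ converge locally uniformly to the functions $r$ and
$\psi$ on $\Sigma$.
\end{lemma}

\begin{proof}
In both cases, the rescaled velocities tend to $0$ on the sets where the
rescaled $\rho$ is bounded above and below. By~\eqref{derivatives} and
interpolation, so do their derivatives. The rescaled hypersurfaces at time $0$
subconverge, away from the origin, to a minimal hypersurface $\Sigma$. It has the
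stated form, by Definition~\ref{modeled} in case (a) and by
Lemma~\ref{rigidity} in case (b).

By~\eqref{drift}, along a trajectory that starts in a compact subset of the
smooth part of $\Sigma$, both the position and $|A|$ change by $o(1)$ in bounded
time. So that subset is static in the limit. At any other time, the rescaled
hypersurface is modeled and contains this nearly static piece. Since
$|A|\asymp1/\rho$, its center and waist are bounded, and they tend to $0$ if
$\Sigma$ is a cone. Since it is a single graph in each shell, it has no other
sheets. In case (a), it converges to a model with the limiting center and waist.
That model is $\Sigma$, which determines its center and waist. This gives the
convergence of $\rho$ and $\psi$.
\end{proof}

In particular, taking $t_j=0$ and $r_j=1$ in case (a), we see that
$|z(t)|\le1/10$ and $\lambda(t)\le1/5$ for all $t$, provided $\delta$ and $a$ are
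small. The same proof gives the following variant, in which the limit is
identified by the initial data.

\begin{lemma}\label{macro}
Suppose that $a_j\to0$, that the parameters $\lambda_0$ converge to $\mu$, and
that $\sup_{\rho\ge c}|V|\to0$ for each $c>0$. Then the flows $M_j(\cdot)$
converge to the static flow $S_\mu$. If $\mu>0$, the convergence is smooth. If
$\mu=0$, it is smooth away from the origin, and the centers and waists tend to
$0$ uniformly. In both cases, $A$ changes by $o(1)$ along the trajectories in
$\{\rho\ge1\}$.\qed
\end{lemma}

\section{The Speed of the Waist}\label{speed}

As a Lipschitz substitute for $\lambda(t)$, we use
\[
 w(t)=\frac{\max_S|A|}{\max_{M(t)}|A|}.
\]
Then $w(t)\asymp\lambda(t)$, and $\rho\asymp w(t)$ at each point where $|A|$
attains its maximum on $M(t)$. If $X$ and $Y$ are spacetime points of the flow,
we say that $Y$ is \textbf{adjacent} to $X$ if
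\[
 \tfrac12\le\rho(Y)/\rho(X)\le2
 \quad\text{and}\quad |t(Y)-t(X)|\le\rho(X)^2.
\]

\begin{lemma}\label{waist}
There is an $\eta\in(0,1/200]$ with the following property. Suppose that
$\delta,a\le\eta$, that $w$ is differentiable at $t$, and that $|A|$ attains its
maximum on $M(t)$ at $X$. Suppose also that $\rho(X)\le\eta$, that $f(X)\ne0$,
and that $|f(Y)-f(X)|\le2\eta|f(X)|$ for all $Y$ adjacent to $X$. Then
\[
 \frac12\le\frac{\kappa\,w^2w'}{f(X)}\le2.
\]
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\eta_j\to0$, and apply
Lemma~\ref{limits}(a) with $r_j=\rho(X_j)$. The limit is a leaf, and the $X_j$
converge to a point where its $|A|$ is maximal. Near that point, the functions
$r_j^2V/f(X_j)$ converge uniformly to $\psi$. By~\eqref{V-equation} and parabolic
estimates, they converge in $C^2$. This remains true if the initial time is
within rescaled time $1$ of $X_j$. For then $|f(X_j)|\asymp a_j$
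by~\eqref{initial-speed}, and~\eqref{initial-bounds} bounds the derivatives of the
normalized initial data.

The derivative of $\max|A|^2$ equals $\partial_t|A|^2$ at $X_j$, which is linear
in $V$ and $\nabla^2V$. Hence, after normalization, it converges to the
derivative of $\max|A|^2$ for a leaf that dilates with normal velocity $\psi$.
By~\eqref{dilation}, $\kappa w^2w'/f(X_j)\to1$, a contradiction.
\end{proof}

We fix this $\eta$, and we let $\sigma=1/50$. Our goal is the following
inequality, with $\Lambda\le Ca$:
\begin{equation}\label{osc}
 |f(Y)-f(X)|\le\eta|f(X)|+\Lambda\rho(X)^{3/2}
 \quad\text{if $\rho(X)\le1$ and $Y$ is adjacent to $X$}.
\end{equation}
It says that wherever $f$ is not very small, it is nearly constant.

\begin{lemma}\label{chain}
Suppose that~\eqref{osc} holds, and that $\rho(X)$, $\rho(Y)$, and
$|t(X)-t(Y)|^{1/2}$ are at most $R$, where $R\le1$. Let
$\Theta=R^2/(\rho(X)\rho(Y))$.
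\begin{enumerate}[\upshape(1)]
\item $|f(Y)|\le C\Theta^\sigma(|f(X)|+\Lambda R^{3/2})$.
\item There is a constant $C_1$ such that if
$|f(X)|(\rho(X)/R)^\sigma\ge C_1\Lambda R^{3/2}$, then
\[
 f(Y)/f(X)\ge c\,\Theta^{-\sigma}
 \quad\text{and}\quad \Lambda\rho(Y)^{3/2}\le\eta|f(Y)|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Join $X$ to $Y$ by a chain of points, each adjacent to its predecessor, as
follows. At time $t(X)$, double $\rho$ repeatedly, with a shorter last step,
until $\rho=R$. Pass to time $t(Y)$ in one step. Then decrease $\rho$ in the same
way. The number of steps is at most $\log_2\Theta+3$, and the sum of $\rho^{3/2}$
along the chain is at most $CR^{3/2}$. Since $1+\eta\le2^\sigma$, this gives~(1).

For (2), note that at a point $Z$ of the chain where
$\Lambda\rho(Z)^{3/2}\le\eta|f(Z)|$, the next step preserves the sign of $f$ and
multiplies $|f|$ by at least $1-2\eta\ge2^{-\sigma}$. If this has been the case at
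all points before $Z$, then
\[
 |f(Z)|\ge c|f(X)|\Bigl(\frac{\rho(X)\rho(Z)}{R^2}\Bigr)^\sigma
 \ge cC_1\Lambda\rho(Z)^{3/2}.
\]
So if $C_1=1/(c\eta)$, it is the case at $Z$ also, and (2) follows by induction.
\end{proof}

\begin{theorem}\label{estimate}
There is a constant $C$ such that if $\delta$ and $a$ are sufficiently small,
then~\eqref{osc} holds with $\Lambda=Ca$, and $|V|\le Ca$ wherever $\rho\ge1/4$.
\end{theorem}

\begin{proof}
For a given flow, let $\Lambda$ be the least number $\ge a$ such
that~\eqref{osc} holds and such that $|V|\le\Lambda$ on $\{\rho\ge1/4\}$. It is
finite because the flow is smooth. Suppose that the theorem fails. Then there
are flows with $\delta_j\to0$, $a_j\to0$, and $\Lambda_j/a_j\to\infty$. We pass to
subsequences freely.

\smallskip
\noindent\textbf{Step 1}: $\sup_{\rho\ge c}|V|=o(\Lambda_j)$ \emph{for each $c>0$.}

By Lemma~\ref{limits}(a), the flows converge to a static $S_\mu$. By
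Lemma~\ref{chain}(1) with $R=\rho(X)=1$, we have $|f|\le C\Lambda_j\rho^{-\sigma}$
on $\{\rho\le1\}$. Thus, by~\eqref{V-equation}, the functions $V/\Lambda_j$
converge to $v\psi$, where $v$ solves~\eqref{heat} and
$|v|\le C(r^{-\sigma}+r^2)$. By~\eqref{initial-bounds}, the convergence holds up to
time $0$, and $v(\cdot,0)=0$. So $v=0$ by Theorem~\ref{liouville}(1). This proves
the claim inside $\overline{B(0,10)}$. Outside that ball, $|A|\le1$, so the claim
follows from~\eqref{V-equation} and the maximum principle.

\smallskip
\noindent\textbf{Step 2}: \emph{The blowup.}

By Step 1 and the minimality of $\Lambda_j$, there are points $X_j$ with
$r_j:=\rho(X_j)\le1$, and points $Y_j$ adjacent to them, such that
\begin{equation}\label{bad}
 |f(Y_j)-f(X_j)|\ge\eta|f(X_j)|+\tfrac12\Lambda_jr_j^{3/2}.
\end{equation}
By Step 1 again, $r_j\to0$. Let $m_j=|f(X_j)|+\Lambda_jr_j^{3/2}$. Apply
Lemma~\ref{limits}(a) at the times $t(X_j)$ and the scales $r_j$. We get a static
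limit $\Sigma$, defined on a time interval $I$. By Lemma~\ref{chain}(1), in the
rescaled coordinates,
\[
 |f|/m_j\le C\rho^{-\sigma}\max\{1,\rho,|t|^{1/2}\}^{3/2+2\sigma}
\]
on regions that exhaust $\Sigma\times I$. By~\eqref{V-equation} and the
convergence of $\psi$, the functions $f/m_j$ converge locally uniformly to a
solution $v$ of~\eqref{heat} that satisfies the same bound.

If $I$ is unbounded below, then $v$ is constant by Theorem~\ref{liouville}(2).
Suppose instead that $I$ has a first point. Since $r_j\to0$,
\eqref{initial-speed} shows that $f=-a_j(1+o(1))$ at the initial time, on compact
subsets of the smooth part of $\Sigma$. Thus $a_j/m_j$ is bounded.
By~\eqref{initial-bounds}, the convergence holds up to the initial time, and $v$ is
initially constant. So $v$ is constant by Theorem~\ref{liouville}(1).

But by~\eqref{bad}, the values of $v$ at the limits of the $X_j$ and of the $Y_j$
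differ by at least $\eta$. This contradiction proves the theorem.
\end{proof}

We now fix $\delta\le\eta$ small enough for all of the above. From here on,
$\Lambda=Ca$ is as in Theorem~\ref{estimate}. By Lemma~\ref{chain}(1),
\begin{equation}\label{small}
 |V|\le Ca\max\{1,\rho^{-2-\sigma}\}.
\end{equation}
Consequently, Lemma~\ref{macro} applies to any sequence of our flows with
$a_j\to0$.

\begin{lemma}\label{signs}
There is a $\rho_1>0$ such that the following holds if $a$ is small. At each
point with $\rho\le\rho_1$,
\[
 f\le-ca\rho^\sigma\quad\text{if } t\le1/10,
 \qquad f\ge ca\rho^\sigma\quad\text{if } t\ge1/2,
\]
and in both cases $\Lambda\rho^{3/2}\le\eta|f|$.
\end{lemma}

\begin{proof}
Fix $R>0$, independent of $a$, such that $R^2\le1/10$ and
$C_1\Lambda R^{3/2}\le a/5$. Suppose that $a_j\to0$ and that the parameters
$\lambda_0$ tend to $0$. By Lemma~\ref{macro}, \eqref{small},
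and~\eqref{initial-speed}, the functions $f/a_j$ subconverge to a solution
of~\eqref{heat} on the cone that is $O(r^{-\sigma}+r^2)$ and is initially $r^2-1$.
By Theorem~\ref{liouville}(1), the limit is $r^2+6t-1$.

Hence there is a $\mu_0>0$ such that if $a,\lambda_0\le\mu_0$, then on
$\{\rho=R\}$ we have $f\le-a/5$ for $t\le1/10$ and $f\ge a$ for $t\ge1/2$. The
assertions on $\{\rho\le R\}$ then follow from Lemma~\ref{chain}(2). If instead
$\lambda_0\ge\mu_0$ and $a$ is small, then $\rho\ge c\mu_0$ everywhere by
Lemma~\ref{macro}. So we may take any $\rho_1<\min\{R,c\mu_0\}$.
\end{proof}

The next theorem is our version of Glaeser's inequality. It is here that we use
the assumption that the flow is modeled on the whole interval $[0,1]$, in the
future as well as in the past.

\begin{theorem}\label{slow}
There is a $\rho_2>0$ such that if $a$ is small, then $|f|\le\rho^{11/10}$
wherever $\rho\le\rho_2$. In particular, $\rho|V|\le C\rho^{1/10}$ there.
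\end{theorem}

\begin{proof}
We may assume that $\Lambda\le1$. Suppose that $|f(X)|>\eps^{1.1}$, where
$\eps=\rho(X)$ is small. Let $R=\eps^{0.8}$. Since
$\eps^{1.1+0.2\sigma}\ge C_1\eps^{1.2}$, Lemma~\ref{chain}(2) applies. So at every
point $Y$ with $\rho(Y)\le R$ and $|t(Y)-t(X)|\le R^2$, the function $f$ has the
same sign as at $X$, and
\[
 |f(Y)|\ge c\,\eps^{1.1+0.4\sigma}\bigl(\rho(Y)/\eps\bigr)^\sigma,
 \qquad \Lambda\rho(Y)^{3/2}\le\eta|f(Y)|.
\]
By~\eqref{osc}, Lemma~\ref{waist} applies at those of the points $Y$ where $|A|$
is maximal.

Suppose that $f(X)<0$. Then $t(X)<1/2$ by Lemma~\ref{signs}, so the flow is defined
on $[t(X),t(X)+R^2]$. At the beginning of that interval, $w\le C\eps$. By
Lemma~\ref{waist}, $w$ decreases throughout the interval, and
\[
 \frac d{dt}\Bigl(\frac w\eps\Bigr)^{3-\sigma}\le-c\,\eps^{-1.9+0.4\sigma}.
\]
Hence $w$ reaches $0$ within time $C\eps^{1.89}$, which is less than
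$R^2=\eps^{1.6}$. That is impossible, because the flow is smooth.

If $f(X)>0$, then $t(X)>1/10$ by Lemma~\ref{signs}, and we get the same
contradiction by going backward in time from $t(X)$.
\end{proof}

Thus Lemma~\ref{limits}(b) applies to our flows.

\section{Existence}\label{existence}

\begin{theorem}\label{improve}
Let $\delta'>0$ be small. If $a$ is sufficiently small, then the flow of every
thick hypersurface is $\delta'$-modeled.
\end{theorem}

\begin{proof}
Suppose that $a_j\to0$ and that $M_j(t_j)$ is not $\delta'$-modeled. By
Lemma~\ref{macro}, we may assume that the flows converge to a static $S_\mu$.
Since $r|A|\to\sqrt6<3$ on $S_\mu$, the last assertion of that lemma
and the form of the initial data give condition (3) of Definition~\ref{modeled}.
If $\mu>0$, the smooth convergence also gives conditions (1) and (2). Thus
$\mu=0$, and $\lambda_j(t_j)\to0$.

Apply Lemma~\ref{limits}(b) with $r_j=\lambda_j(t_j)$. The limit is congruent to a
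leaf. Scaling back the center and waist of that leaf, we get a new center and a
new waist for $M_j(t_j)$, for which condition (1) holds. So condition (2) fails
at some scale $R_j$. After passing to a subsequence, there are three
possibilities. If $R_j/r_j$ is bounded, the failure contradicts the convergence to
the leaf. If $R_j/r_j\to\infty$ and $R_j\to0$, it contradicts
Lemma~\ref{limits}(b) at the scales $R_j$. If $R_j$ is bounded below, it
contradicts the convergence to $\CC$ in Lemma~\ref{macro}.
\end{proof}

Fix $\delta'$ so much smaller than $\delta$ that every hypersurface sufficiently
near a $\delta'$-modeled one, and every smooth limit of $\delta'$-modeled ones, is
$\delta$-modeled.

\begin{proof}[Proof of Theorem~\ref{open}]
Openness follows from Theorem~\ref{improve}, since a smooth flow depends
continuously on its initial hypersurface.

Suppose that $\lambda_0=1/10$. Then the initial curvature and its derivatives are
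bounded independently of $a$. As long as the curvature at most doubles,
\eqref{V-equation} and~\eqref{initial-bounds} show that $V$ and its derivatives are
$O(a)$, so the hypersurface and its curvature change by $O(a)$. Thus, for small
$a$, the flow exists up to time $1$ and is $\delta$-modeled with center $0$ and
waist $1/10$.

Suppose that $\lambda_0=a^{2/5}$ and that the hypersurface is thick. Then
$w(0)\le Ca^{2/5}$. By Lemmas~\ref{signs} and~\ref{waist}, $w$ decreases for
$t\le1/10$, and $(w^{3-\sigma})'\le-ca$. So $w$ reaches $0$ within time
$Ca^{(2/5)(3-\sigma)-1}\le Ca^{0.19}$, a contradiction.
\end{proof}

\begin{theorem}\label{critical}
Let $M$ be critical, and let $T$ be its first singular time. Then $T\le1/2$.
There is a point $p_*$, and there are thick hypersurfaces $M_j\to M$ and times
$t_j\to T$, such that
\begin{equation}\label{pinch}
 \lambda_j(t_j)\to0\quad\text{and}\quad z_j(t_j)\to p_*.
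\end{equation}
The point $p_*$ is the only singular point at time $T$, and every tangent flow
at $(p_*,T)$ is a static rotation of $\CC$ with multiplicity one.
\end{theorem}

\begin{proof}
For a thick hypersurface, Lemmas~\ref{signs} and~\ref{waist} show that $w$ is
increasing at those times $t\ge1/2$ at which it is below a fixed constant. Thus a
bound for the curvature on $[0,1/2]$ gives a bound on $[0,1]$. If $T>1/2$, the
flows of thick hypersurfaces converging to $M$ would therefore have uniformly
bounded curvature. So the flow of $M$ would be smooth on $[0,1]$, and it would be
$\delta$-modeled by Theorem~\ref{improve}. But $M$ is not thick. Thus $T\le1/2$.

Choose $t_j\uparrow T$ such that $\max_{M(t_j)}|A|\to\infty$. If the thick
hypersurfaces $M_j$ converge to $M$ sufficiently fast, then
$\lambda_j(t_j)\to0$. Passing to a subsequence gives~\eqref{pinch}.

Let $R_k\to0$. If $j=j(k)$ is large enough, then $\lambda_j(t_j)$,
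$|z_j(t_j)-p_*|$, and $|t_j-T|^{1/2}$ are $o(R_k)$. Also, the flows $M_j(\cdot)$
and $M(\cdot)$ are as close as we like on $[0,T-R_k^2/k]$. By
Lemma~\ref{limits}(b), the rescalings of $M(\cdot)$ about $(p_*,T)$ by $1/R_k$
subconverge to a static rotation of $\CC$, smoothly away from the origin. By the
area bound, no area concentrates at the origin. This proves the assertion about
tangent flows.

The hypersurfaces $M(t)$, $t<T$, are $\delta$-modeled, and the convergence just
proved shows that their centers tend to $p_*$ as $t\to T$. By~\eqref{basic} and
condition (3) of Definition~\ref{modeled}, the curvature stays bounded away from
$p_*$.
\end{proof}

\section{Fattening}\label{fattening}

In this section, $M$ is a critical hypersurface, $(p_*,T)$ is its first
singularity, and $u$ is its level set function. For $\eps>0$, let
\[
 W_\eps^+=\{p\in W:\dist(p,\CC)\ge\eps,\ |p|\le1/\eps\},
\]
and define $W^-_\eps$ in the same way with $\RR^8\setminus W$ in place of $W$.

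\begin{lemma}\label{sides}
For each $\eps>0$, the following holds if $a$ is sufficiently small. For every
critical $M$ and every $R\in(0,\sqrt{1-T}]$, there is a $Q\in O(8)$ such that
\[
 \pm u(p_*+RQp,\ T+R^2t)\ge0\qquad\text{for } p\in W^\pm_\eps,\ t\in[0,1].
\]
\end{lemma}

\begin{proof}
Consider flows of thick hypersurfaces with $a\to0$, together with times $t_0$
and scales $R\le1$ such that $\lambda(t_0)\le aR$. Rescale about $(z(t_0),t_0)$ by
$1/R$. A subsequence converges to a static rotation of $\CC$, by
Lemma~\ref{limits}(b) if $R\to0$, and by Lemma~\ref{macro} if $R$ is bounded
below. Hence, if $a$ is small, each such rescaled flow has $QW^+_{\eps/2}$ outside
it and $QW^-_{\eps/2}$ inside it, for some $Q$, at all rescaled times in $[-1,2]$
at which it is defined.

Now fix such an $a$, a critical $M$, and $R$. The previous paragraph applies to the
flows and times in~\eqref{pinch} once $j$ is large. Pass to a subsequence along
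which the $Q$ converge, and use (L1).
\end{proof}

Let $E$ be the expander of Lemma~\ref{expander}, and let $b=\frac12\dist(0,E)$.
Choose $s_0>0$ such that $\sqrt{s_0}\,E\subset B(0,b/2)$. Then choose $\eps>0$ so
small that
\begin{enumerate}[(E1)]
\item $\sqrt s\,\partial E\subset W_\eps^+$ for $s_0\le s\le1$;
\item every point of $\partial B(0,b)$ lies in $W^+_\eps$, or in $\sqrt s\,E$ for
some $s\in(0,1/4]$;
\item $W_\eps^-\cap B(0,b)$ has nonempty interior.
\end{enumerate}
We assume that $a$ is small enough for Lemma~\ref{sides} to hold with this $\eps$.

\begin{theorem}\label{pop}
For $0<\tau\le1-T$, we have $u(\cdot,T+\tau)\ge0$ on $B(p_*,b\sqrt\tau)$, and
$F_{T+\tau}(M)$ has nonempty interior.
\end{theorem}

\begin{proof}
Fix $k>0$, and let $Z(t)=\{u(\cdot,t)\le-k\}$. By~\eqref{pinch} and (L1),
$u(p_*,T)=0$. So $Z$ is disjoint from a spacetime neighborhood of $(p_*,T)$.
Suppose that $\dist(p_*,Z(T+\tau))\le b\sqrt\tau$ for some $\tau\in(0,1-T]$, and
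take the first such $\tau$. Rescale about $(p_*,T)$ by $1/\sqrt\tau$, and rotate as
in Lemma~\ref{sides}. Keeping the name $Z$ for the result, we have
\begin{gather*}
 Z(t)\cap B(0,b\sqrt t)=\emptyset\quad(0<t<1),\\
 Z(t)\cap W^+_\eps=\emptyset\quad(0\le t\le1).
\end{gather*}
Comparison with shrinking spheres shows that $Z(1)$ is disjoint from the open
ball $B(0,b)$. So $Z(1)$ contains a point $q$ with $|q|=b$. By (E2),
$q\in\sqrt s\,E$ for some $s\le1/4$.

Consider the mean curvature flow
\[
 t\in(1-s,1]\mapsto\sqrt{t-1+s}\;E.
\]
While $t-1+s\le s_0$, it lies in $B(0,b/2)$, and so it is disjoint from $Z(t)$.
Afterward, its boundary lies in $W_\eps^+$ by (E1). By (L3), it is disjoint from
$Z(t)$ up to and including time $1$. But at time $1$ it contains $q$. This
contradiction shows that $u(\cdot,T+\tau)>-k$ on $B(p_*,b\sqrt\tau)$. Letting
$k\to0$ gives the first assertion.

By Lemma~\ref{sides} and (E3), $u(\cdot,T+\tau)\le0$ on a nonempty open subset of
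$B(p_*,b\sqrt\tau)$. Thus $u(\cdot,T+\tau)$ vanishes on that subset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $K_*$ so that the $M_{a,\lambda_0}$ lie in the given component of $\Hh$. Let
$B_0$ be a closed ball in $B(0,b/2)\setminus W$. The leaves lie in $W$. So by
Lemma~\ref{macro}, if $a$ is small, then
\begin{equation}\label{thick-side}
 u(\cdot,1)<0\ \text{on $B_0$}\qquad\text{for every thick hypersurface.}
\end{equation}
By the same lemma and~\eqref{pinch}, we may assume that $|p_*|<b/10$ for every
critical hypersurface. Since $1-T\ge1/2$, Theorem~\ref{pop} gives
$u(\cdot,1)\ge0$ on $B_0$. By~\eqref{thick-side} and (L1), the opposite inequality
also holds. Thus
\begin{equation}\label{wall}
 u(\cdot,1)=0\ \text{on $B_0$}\qquad\text{for every critical hypersurface.}
\end{equation}

Let $\Uu$ be the set of normal graphs over the $M_{a,\lambda_0}$,
$a^{2/5}\le\lambda_0\le1/10$, of smooth functions with $C^{12}$ norm less than
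$a^{30}$. It is open and connected. Let $\Uthick$, $\Uthin$, and $\Ww$ consist of
its thick, thin, and critical members. By Theorem~\ref{open}, $\Uthick$ and
$\Uthin$ are open and nonempty. Hence $\Ww$ is nonempty. Assertion~(i) is
Theorem~\ref{critical}. Assertion~(ii) follows from Theorem~\ref{pop}
and~\eqref{wall}. The first half of (iii) is~\eqref{thick-side}.

Finally, let $M\in\Uthin$ be a graph over $M_{a,\lambda_0}$. Deform its graph
function linearly to the constant $a^{25}$. Then increase the parameter from
$\lambda_0$ to $1/10$, keeping that constant graph function. This gives a path of
admissible hypersurfaces. By Lemma~\ref{nested}, all of them, except for $M$
itself, strictly enclose $M$. The path ends at a thick hypersurface, so it
contains a critical one. By~\eqref{wall} and (L2), $B_0$ lies outside $F_1(M)$.
\end{proof}

\end{document}
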